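\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\ncal}{\mathcal N}
\newcommand{\dcal}{\mathcal D}
\newcommand{\jcal}{\mathcal J}
\newcommand{\kahler}{K\"ahler }

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Large fluctuations of the number of random zeros]
{Large fluctuations of the number of random zeros on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

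\begin{abstract}
We count the simultaneous zeros, in a smoothly bounded open set $U$, of $m$ independent Gaussian sections of the $N$-th power of a positive line bundle over a compact \kahler manifold of dimension $m$. We show that the logarithm of the probability of an excess, or of a deficit, of at least $t$ zeros is asymptotic to
$$-\frac{8m\,\pi^{2m}}{3\,(m!)^3}\;\frac{t^3}{N^{2m-1}\,\vol(\partial U)^2}$$
whenever $N^{m-1/2}\sqrt{\log N}\ll t\ll N^m$. This is the cubic law of Jancovici, Lebowitz and Manificat, with its exact constant, in every dimension. For systems of $\operatorname{SU}(m+1)$ polynomials, we also find the exact rate function for an excess of order $N^m$ in a ball. The main tool is a sharp bound for negative moments of resultants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to compute the probability that a random system of $m$ equations in $m$ complex variables has an unusual number of solutions in a given domain.

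Let $(L,h)$ be a positive Hermitian holomorphic line bundle over a compact connected complex manifold $M$ of dimension $m$, and give $M$ the \kahler form $\omega=\frac i2\Theta_h$. The $L^2$ inner product defined by $h^N$ and $\omega^m/m!$ determines a standard complex Gaussian measure on $H^0(M,L^N)$. We take $m$ independent sections $s=(s_1,\dots,s_m)$ with this law, and for an open set $U\subset M$ we put
$$\ncal^U_N=\#\{z\in U: s_1(z)=\dots=s_m(z)=0\}.$$
For large $N$ the zeros are almost surely simple, their total number is not random, and their expected distribution is
\begin{equation}\label{mean}
\big(1+O(1/N)\big)\,(N\omega/\pi)^m;
\end{equation}
see \cite{SZ1,SZ2}. Shiffman and Zelditch \cite{SZ2} proved that the variance of $\ncal^U_N$ is asymptotic to a universal multiple of $N^{m-1/2}\vol_{2m-1}(\partial U)$, and Guo \cite{Gu} recently proved asymptotic normality. Our main result describes the fluctuations that exceed the surface order $N^{m-1/2}$. They are not Gaussian, but they too depend on the geometry only through the volume of the boundary.

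\begin{theo}\label{main}
Let $(L,h)\to M$ be as above, and let $U\subset M$ be an open set with nonempty $\mathcal C^2$ boundary. Suppose that $t=t_N>0$ satisfies
\begin{equation}\label{range}
\frac{t}{N^{m-1/2}\sqrt{\log N}}\to\infty,\qquad \frac t{N^m}\to0 .
\end{equation}
Then for each choice of sign,
$$\log\Prob\Big(\pm\big(\ncal^U_N-\E\ncal^U_N\big)\ge t\Big)
=-\big(\kappa_m+o(1)\big)\,\frac{t^3}{N^{2m-1}\,\vol_{2m-1}(\partial U)^2},
\qquad \kappa_m=\frac{8m\,\pi^{2m}}{3\,(m!)^3}.$$
\end{theo}

For deviations of order $N^m$ one expects the answer to depend on the global geometry. We determine the upper tail in the basic example, that of the $\operatorname{SU}(m+1)$ polynomials
\begin{equation}\label{kostlan}
p_j(z)=\sum_{|J|\le N}c_{jJ}\binom NJ^{1/2}z^J\qquad(1\le j\le m),
\end{equation}
where the $c_{jJ}$ are independent standard complex Gaussians. This is the case of $\mathcal O(1)\to\CP^m$ with the Fubini--Study metric. The expected number of zeros in the ball $\{|z|<r\}\subset\C^m$ is $(xN)^m$, where $x=r^2/(1+r^2)$.

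\begin{theo}\label{ball}
Let $U=\{|z|<r\}$ and $x=r^2/(1+r^2)$, and put
$$D(y)=y\log\frac yx+(1-y)\log\frac{1-y}{1-x},\qquad
I(y)=\frac m{(m-1)!}\int_0^1\big(D(y)-D(v)\big)^+\,v^{m-1}\,dv .$$
For the system \eqref{kostlan} we have, uniformly for $x+\sqrt{(\log N)/N}\le y\le1$,
$$\log\Prob\big(\ncal^U_N\ge(yN)^m\big)=-N^{m+1}I(y)+O\big((y-x)N^m\log N\big).$$
\end{theo}

Since $t/N^m$ may tend to zero arbitrarily slowly in Theorem \ref{main}, a diagonal argument gives the leading behavior of the macroscopic rate on any manifold.

\begin{cor}\label{macro}
Let $(L,h)\to M$ and $U$ be as in Theorem \ref{main}. The upper and lower limits, as $N\to\infty$, of
$$N^{-m-1}\log\Prob\Big(\pm\big(\ncal^U_N-\E\ncal^U_N\big)\ge\delta N^m\Big)$$
are both asymptotic to $-\kappa_m\delta^3/\vol_{2m-1}(\partial U)^2$ as $\delta\to0$.
\end{cor}

We now review earlier work. The cubic law was predicted for Coulomb systems by Jancovici, Lebowitz and Manificat \cite{JLM}. For the zeros of the Gaussian entire function of one variable in a large disc, Nazarov, Sodin and Volberg \cite{NSV} established the predicted exponents, following work of Sodin--Tsirelson \cite{ST} and Krishnapur \cite{Kr}. Ghosh and Nishry \cite{GN} found the exact constants in that model, for macroscopic deviations and in part of the cubic range. Zeitouni and Zelditch \cite{ZZ} proved a large deviation principle for zeros on $\CP^1$. In higher dimensions, Shiffman, Zelditch and Zrebiec \cite{SZZ} obtained bounds of the form $e^{-cN^{m+1}}$ for the zero hypersurface of a single section, and Zhu \cite{Zh} studied the constant in its hole probability. For simultaneous zeros with $m\ge2$, the tail bounds that we know of in the literature come from the method of Dinh and Sibony \cite{DS}, which gives $e^{-cN}$ for macroscopic deviations. To our knowledge, no exact tail asymptotics were known in that case.

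The results of \cite{GN,ZZ} use the explicit joint density of the zeros. For $m\ge2$ and large $N$ there is no such density, since the zeros have more coordinates than the system has free parameters. Moreover, the convergence of the potentials $\frac1N\log|s_j|$ does not control the intersection of the hypersurfaces. Our proof has three ingredients:

\begin{itemize}
\item A sharp bound for the negative moments of certain norms of the resultant (Theorem \ref{moment}). These norms play the role that circular means play in Jensen's formula. A theorem of Berndtsson shows that the moments can only increase under a toric degeneration. Two degenerations turn the resultant into a monomial, whose exponents are spread evenly over the coefficients.

\item A similar bound for the discriminant. It shows that, with overwhelming probability, few zeros are sensitive to exponentially small perturbations (Proposition \ref{flat}).

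\item A comparison between any two domains in any two manifolds (Proposition \ref{transfer}). We pack the two boundaries with small balls of the same radii, and transfer the Taylor polynomials of the sections from one packing to the other. This reduces Theorem \ref{main} to Theorem \ref{ball}.
\end{itemize}

Several of the underlying ideas are borrowed. Bounding singular integrals by degeneration goes back to the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}, and Berndtsson and Lempert \cite{BL} used monotonicity along a degeneration to obtain sharp constants in $L^2$ extension. The degeneration of the zeros is the polyhedral homotopy of \cite{HS}, and that of the resultant is taken from \cite{GKZ}. The lower bound in Theorem \ref{ball} adapts the dominant term argument of \cite{ST,Kr}.

We do not treat the moderate deviations below the range \eqref{range}. For deviations of order $N^m$, we obtain the exact rate only in the situation of Theorem \ref{ball}.

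In \S\ref{background} we collect the facts that we need about resultants and plurisubharmonic (psh) functions. The moment bound is proved in \S\ref{s-moment} and applied to balls in \S\ref{s-ball}. The local estimates are given in \S\ref{s-local}, and Theorem \ref{main} is proved in \S\ref{s-domain}.

\section{Background}\label{background}

\subsection{Resultants}\label{s-res}

Let $p=(p_1,\dots,p_m)$ be polynomials of degree at most $n$ on $\C^m$, and let $R(p)$ be the resultant of their homogeneous parts of degree $n$. It is a homogeneous polynomial of degree $mn^{m-1}$ in the $d=m\binom{n+m}m$ coefficients of $p$. If $R(p)\ne0$, then $p$ has $n^m$ zeros counted with multiplicity. Poisson's formula \cite[Ch.~3, \S3]{CLO} states that for $\deg q\le e$,
\begin{equation}\label{poisson}
R(p)^e\prod_{p(z)=0}q(z)=\pm\operatorname{Res}(p_1,\dots,p_m,q),
\end{equation}
which is a polynomial in the coefficients of $p$ and $q$.

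Let $\rho$ be psh on $\C^m$, with $e^\rho$ continuous and $\rho\le\log(1+|z|^2)+O(1)$. We define
\begin{equation}\label{Phi}
\Phi_\rho(p)=\log|R(p)|^2+\sum_{p(z)=0}\rho(z).
\end{equation}
The zeros form a finite branched covering of $\{R\ne0\}$, so $\Phi_\rho$ is psh there. Averaging the logarithm of the modulus of \eqref{poisson} over Gaussian polynomials $q$ of degree one shows that $\Phi_\rho$ is locally bounded above near $\{R=0\}$. Hence it extends to a psh function on $\C^d$. The same holds jointly in a parameter, if $\rho$ is jointly psh and its growth bound is locally uniform.

\subsection{Log-homogeneous functions}

Throughout, $c$ is a standard Gaussian vector in $\C^d$. A psh function $\Phi\not\equiv-\infty$ is \emph{log-homogeneous of degree $e$} if $\Phi(\lambda c)=\Phi(c)+e\log|\lambda|^2$ for $\lambda\in\C^*$. For example, $\Phi_\rho$ has degree $mn^{m-1}$.

\begin{lem}\label{sup}
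If $\Phi$ is psh and log-homogeneous of degree $e$, then
$$\Phi(a)\le\E\Phi+e\,(\log|a|^2+1)\qquad\text{for all }a\ne0.$$
\end{lem}

\begin{proof}
We may assume that $|a|=1$. Write $c=\xi a+c'$ with $c'\perp a$. Averaging over the rotations $e^{i\alpha}c'$ gives $\E\Phi(c)\ge\E\Phi(\xi a)=\Phi(a)+e\,\E\log|\xi|^2\ge\Phi(a)-e$.
\end{proof}

The norm $|c|$ is independent of $c/|c|$, and $\Prob(|c|^2\le2d)\ge\frac12$. So in estimating the expectation of a nonnegative scale-invariant quantity, we may restrict to $|c|^2\le2d$ at the cost of a factor $2$.

\begin{lem}\label{degenerate}
Let $\Phi(c,u)$ be psh on $\C^d\times\C$ and log-homogeneous in $c$. Suppose that the law of the random variable $\Phi(c,u)$ depends only on $|u|$. Then
$$\E\,e^{-\Phi(c,1)}\le\E\,e^{-\Phi(c,0)}.$$
\end{lem}

\begin{proof}
We use Berndtsson's theorem \cite[\S1]{Be}: if $\phi$ is psh on $\C^d\times\C$ and $\phi(e^{i\alpha}c,u)=\phi(c,u)$ for real $\alpha$, then $u\mapsto-\log\int e^{-\phi(c,u)}dc$ is subharmonic or identically $-\infty$. For $\phi=\Phi+|c|^2$ this function is radial, so its value at $1$ is at least its value at $0$.
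\end{proof}

\subsection{Radial ensembles}

Let $n\ge2$, and let $b_0,\dots,b_n>0$ be such that the numbers $\tau_k=\log(b_k/b_{k+1})$ increase. The associated \emph{radial ensemble} is
\begin{equation}\label{radial}
p_j(z)=\sum_{|J|\le n}c_{jJ}\,e^{-V(J)/2}z^J,\qquad e^{-V(J)}=b_{|J|}\frac{|J|!}{J!}.
\end{equation}
Thus $\E|p_j(z)|^2=K(z):=\sum b_k|z|^{2k}$. We need two cases: $b_k=\binom nk$, which is \eqref{kostlan}, and $b_k=1/k!$, which we call the \emph{flat ensemble}.

Write $\log K(z)=\psi(\log|z|^2)$. The expected distribution of the zeros is $(\frac i{2\pi}\partial\bar\partial\log K)^m$ by \cite[Prop.~2.2]{SZ2}. So the expected number of zeros with $\log|z|^2<\tau$ is $\psi'(\tau)^m$.

The hyperplanes $v_i+v_{i+1}+\dots+v_j\in\Z$, for $1\le i\le j\le m$, cut $\R^m$ into unimodular lattice simplices. In the coordinates $v_1+\dots+v_i$ this is the standard periodic triangulation. We use its restriction to $\{v_i\ge0,\ \sum v_i\le n\}$, which has $n^m$ simplices $\sigma$. Their $(m-1)$-dimensional faces $F$ are called \emph{facets}, and the $n^{m-1}$ facets in $\{\sum v_i=n\}$ are the \emph{top} facets. We identify simplices and facets with their sets of vertices. For an interior point $v$ of $\sigma$, put
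$$a(\sigma)=(\lfloor v_1\rfloor,\dots,\lfloor v_m\rfloor),\qquad k(\sigma)=\lfloor v_1+\dots+v_m\rfloor .$$
Then $|a|\le k\le|a|+m-1$, where $|a|=\sum a_i$. The number of simplices with $k(\sigma)=k$ is $\mu_k=(k+1)^m-k^m$. Finally, let
$$T=-\sum_{F\text{ top}}\ \sum_{J\in F}V(J).$$

If $G$ is a convex function on $\R$ with slopes in $[0,1]$, we write $\Phi_G$ for the function \eqref{Phi} with $\rho=G(\log|z|^2)$.

\begin{lem}\label{meanPhi}
We have $\E\Phi_G=T+\sum_{k<n}\mu_kG(\tau_k)+O(n^{m-1}\log n)$, with a constant depending only on $m$.
\end{lem}

\begin{proof}
We first show that $\E\log|R|^2=T+O(n^{m-1}\log n)$. By scaling we may take $b_n=1$. Let $H_i=1+\frac12+\dots+\frac1i$, which is the Fubini--Study average of $\log(1+|z|^2)$ over $\C^i$. By \eqref{poisson} in $m-1$ variables, the numbers $E_m=\E\log|R|^2$ satisfy
$$E_m=nE_{m-1}+n^mH_{m-1}+O(n^{m-1}),\qquad E_1=O(1).$$
Hence $E_m=mn^m(H_m-1)+O(n^{m-1})$. On the other hand, if $J$ is a vertex of a top facet and $v$ is any point of that facet, Stirling's formula gives $-V(J)=-\sum v_i\log(v_i/n)+O(\log n)$. The main term has average $n(H_m-1)$ over the face $\{\sum v_i=n\}$. So $T=mn^m(H_m-1)+O(n^{m-1}\log n)$.

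Next let $\psi_0(\tau)=\max_k(\log b_k+k\tau)$. Then $0\le\psi-\psi_0\le\log(n+1)$, and this difference decays exponentially at $\pm\infty$ together with its derivative. The function $S=\sum_{i<m}(\psi')^i(\psi_0')^{m-1-i}$ is nondecreasing with values in $[0,mn^{m-1}]$. Two integrations by parts give
$$\int G\,d(\psi')^m-\sum_k\mu_kG(\tau_k)=-\int G'S\,(\psi-\psi_0)'\,d\tau=\int(\psi-\psi_0)\,d(G'S),$$
which lies between $0$ and $mn^{m-1}\log(n+1)$.
\end{proof}

\section{A sharp bound for negative moments}\label{s-moment}

Lemma \ref{sup} shows that $\Phi_G$ cannot be much larger than its mean. The following estimate controls its lower tail.

\begin{theo}\label{moment}
Consider a radial ensemble and a convex function $G$ with slopes in $[0,1]$. Let $0=h_0\le h_1\le\dots\le h_n=1$, and for $k<n$ let $\ell_k\le G$ be an affine function of slope $h_k$. Suppose that $\theta>0$ satisfies
\begin{equation}\label{condition}
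\theta\,(m-1)!\left(\frac{k+m-1}{k}\,h_k-h_{k-1}\right)\le1-\frac1n\qquad(1\le k\le n).
\end{equation}
Then, with $C$ depending only on $m$,
$$\log\E\,e^{-\theta(\Phi_G-\E\Phi_G)}\le\theta\sum_{k<n}\mu_k\big(G(\tau_k)-\ell_k(\tau_k)\big)+C\theta\,n^{m-1}\log n.$$
\end{theo}

\subsection{Degeneration of the zeros}\label{s-degen}

For a facet $F$, let $[F]=\det(c_{jJ})_{1\le j\le m,\,J\in F}$, with the vertices in lexicographic order. For $F\subset\sigma$, let $\lambda_{\sigma F}$ be the affine function on $\R^m$ that equals $0$ on $F$ and $1$ at the remaining vertex of $\sigma$. By unimodularity, $\nabla\lambda_{\sigma F}$ is the primitive integer normal of $F$ pointing into $\sigma$. In particular, $\lambda_{\sigma F}=-\lambda_{\sigma'F}$ if $F=\sigma\cap\sigma'$.

If $W$ is a function on the lattice points, we let $W_\sigma$ be the affine function that agrees with $W$ at the vertices of $\sigma$. We call $W$ \emph{strictly convex} if these pieces form a convex function and are pairwise distinct. An example is $W^0(J)=\sum_{i\le j}(J_i+\dots+J_j)^2$. For the function $V$ in \eqref{radial},
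\begin{equation}\label{gradV}
(\nabla V_\sigma)_i=\tau_k+\log\frac{a_i+1}{k+1},\qquad a=a(\sigma),\ k=k(\sigma).
\end{equation}

Let $W$ be strictly convex and integer valued. For $u\in\C^*$, let $p^u$ be the system obtained from \eqref{radial} by replacing $c_{jJ}$ with $u^{W(J)}c_{jJ}$. The initial form of the resultant for a regular unimodular triangulation is, up to sign, the product of the determinants attached to its simplices \cite[Ch.~8, \S3]{GKZ}. Applied to the top face, this says that for some integer $e$,
\begin{equation}\label{initial}
R(p^u)=\pm u^e\Big(\exp(T/2)\prod_{F\text{ top}}[F]+O(u)\Big).
\end{equation}

Suppose that all the $[F]$ are nonzero, and consider the system obtained from $p$ by keeping only the terms $J\in\sigma$. By Cramer's rule and unimodularity, it has exactly one zero $\zeta_\sigma\in(\C^*)^m$. This zero is simple, and for some $g_\sigma\ne0$,
\begin{equation}\label{cramer}
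e^{-V(J)/2}\zeta_\sigma^J=\pm g_\sigma\,[\sigma\smallsetminus J]\qquad(J\in\sigma).
\end{equation}
Write $\operatorname{Log}z=(\log|z_1|^2,\dots,\log|z_m|^2)$. For all $v\in\R^m$ we have
\begin{equation}\label{affine}
v\cdot\operatorname{Log}\zeta_\sigma-V_\sigma(v)=\log|g_\sigma|^2+\sum_{F\subset\sigma}\lambda_{\sigma F}(v)\log|[F]|^2,
\end{equation}
because both sides are affine and they agree at the vertices.

The integer $W(J)-W_\sigma(J)$ vanishes for $J\in\sigma$ and is positive otherwise. So by the implicit function theorem, $p^u$ has for small $u$ a zero
\begin{equation}\label{zeros}
z_\sigma(u)=u^{-\nabla W_\sigma}\big(\zeta_\sigma+O(u)\big),
\end{equation}
where the product is taken coordinatewise. These $n^m$ zeros are distinct, so there are no others. The error terms are locally uniform in $c$.

A second degeneration takes care of products of the determinants $[F]$.

\begin{lem}\label{brackets}
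Let $\beta_F\ge0$ for each facet $F$, and let $\alpha_{jJ}$ be the sum of the $\beta_F$ over the facets whose $j$-th vertex is $J$. If $\theta>0$ and $\theta\alpha_{jJ}<1$ for all $j,J$, then
$$\E\prod_F|[F]|^{-2\theta\beta_F}\le\prod_{j,J}(1-\theta\alpha_{jJ})^{-1}.$$
\end{lem}

\begin{proof}
Let $r(J)$ be the lexicographic rank of $J$, and replace $c_{jJ}$ by $u^{-jr(J)}c_{jJ}$. By the rearrangement inequality, the lowest power of $u$ in $[F]$ comes from the diagonal term alone. Divide each determinant by this power and apply Lemma \ref{degenerate}. The expectation is then at most $\E\prod|c_{jJ}|^{-2\theta\alpha_{jJ}}=\prod\Gamma(1-\theta\alpha_{jJ})$. Finally, $\Gamma(1-\alpha)\le(1-\alpha)^{-1}$ for $0\le\alpha<1$.
\end{proof}

\subsection{Proof of Theorem \ref{moment}}

For a simplex $\sigma$ with $a=a(\sigma)$ and $k=k(\sigma)$, put
$$x_i=\frac{a_i+1}{|a|+m},\qquad y_\sigma=h_k\,(x_1,\dots,x_m),\qquad
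\rho_\sigma(z)=\ell_k\Big(\sum_ix_i\log\frac{|z_i|^2}{x_i}\Big).$$
Thus $\rho_\sigma$ equals $y_\sigma\cdot\operatorname{Log}z$ plus a constant. Since $\sum x_i=1$, concavity of the logarithm gives $\rho_\sigma\le G(\log|z|^2)$. We shall construct a degeneration in which $\rho_\sigma$ is evaluated at the zero $z_\sigma$.

\medskip\noindent{\it Step 1: the weights.}
We claim that there are a strictly convex integer valued $W$, and a real function $\gamma$ on the finite set $\{y_\sigma\}$, such that
\begin{equation}\label{select}
y_\sigma\cdot\nabla W_\sigma-\gamma(y_\sigma)>y_{\sigma'}\cdot\nabla W_\sigma-\gamma(y_{\sigma'})\qquad\text{whenever }y_{\sigma'}\ne y_\sigma.
\end{equation}
Take $B>\log(n+m)$ and $W^1(J)=\sum\log J_i!+B|J|(|J|-1)/2$. The pieces $W^1_\sigma$ form a convex function, and $(\nabla W^1_\sigma)_i=\log(a_i+1)+Bk$. Choose a $\mathcal C^1$ convex nondecreasing function $G_1$ with slope $h_k$ on $[Bk,Bk+\log(n+m)]$ for each $k<n$. The differentiable convex function $\xi\mapsto G_1(\log\sum e^{\xi_i})$ has gradient $y_\sigma$ at $\nabla W^1_\sigma$. If $\gamma$ is its Legendre transform, then \eqref{select} holds for $W^1$.

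The inequalities are strict, so they persist for the strictly convex function $W^1+\ep W^0$ with $\ep$ small, and for a nearby rational valued function. Multiplying this function and $\gamma$ by a common denominator proves the claim.

\medskip\noindent{\it Step 2: the limit.}
The function
$$\rho(z,u)=\max_\sigma\big(\rho_\sigma(z)+\gamma(y_\sigma)\log|u|^2\big)$$
is psh on $\C^m\times\C^*$ and has the growth required in \S\ref{s-res}. Hence, for any real $e'$,
$$\Phi(c,u)=\Phi_{\rho(\cdot,u)}(p^u)-e'\log|u|^2$$
is psh on $\C^d\times\C^*$ and log-homogeneous in $c$. Its law depends only on $|u|$, and $\Phi(c,1)\le\Phi_G(p)$.

By \eqref{initial}, \eqref{zeros} and \eqref{select}, we can choose $e'$ so that $\Phi$ extends continuously to the points $(c,0)$ where all the $[F]$ are nonzero. At these points,
\begin{equation}\label{limit}
\Phi(c,0)\ge T+\sum_{F\text{ top}}\log|[F]|^2+\sum_\sigma\rho_\sigma(\zeta_\sigma).
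\end{equation}
The continuous extension is psh. The rest of $\{u=0\}$ is an analytic set of codimension two, so $\Phi$ extends to a psh function on $\C^d\times\C$.

Taking the gradient of \eqref{affine} gives
$$\operatorname{Log}\zeta_\sigma=\nabla V_\sigma+\sum_{F\subset\sigma}\log|[F]|^2\,\nabla\lambda_{\sigma F}.$$
By \eqref{gradV}, the value of $\rho_\sigma$ where $\operatorname{Log}z=\nabla V_\sigma$ is $\ell_k\big(\tau_k+\log\frac{|a|+m}{k+1}\big)\ge\ell_k(\tau_k)$. Therefore
\begin{equation}\label{limit2}
\Phi(c,0)\ge T+\sum_k\mu_k\ell_k(\tau_k)+\sum_F\beta_F\log|[F]|^2,\qquad
\beta_F=\mathbf 1_{\{F\text{ top}\}}+\sum_{\sigma\supset F}y_\sigma\cdot\nabla\lambda_{\sigma F}.
\end{equation}
Since $\sum_{F\subset\sigma}\nabla\lambda_{\sigma F}=0$, we have $\sum_F\beta_F=n^{m-1}$.

\medskip\noindent{\it Step 3: the exponents.}
Let $F$ be a facet with a vertex $J$, and let $k=|J|$. If $k=0$, then $\beta_F=0$ because $h_0=0$. For $k\ge1$ there are three cases.

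(a) If $F\subset\{\sum v_i=k\}$, then $\beta_F=h_k-h_{k-1}$. This includes the top facets, as $h_n=1$.

(b) Suppose that $m\ge2$ and $F\subset\{v_i=J_i\}$. Let $\sigma\supset F$ be the simplex on the side $v_i>J_i$, and let $A=|a(\sigma)|+m$. Then $k(\sigma)\le k$ and $k+1\le A\le k+m$. Crossing $F$ changes only $a_i$, so
$$0\le\beta_F=h_{k(\sigma)}\left(\frac{J_i+1}A-\frac{J_i}{A-1}\right)
=\frac{h_{k(\sigma)}}A\left(1-\frac{J_i}{A-1}\right)
\le\frac{h_k}{k+1}\left(1-\frac{J_i}{k+m-1}\right).$$
The formula is also correct when $J_i=0$. The sum of the right side over $1\le i\le m$ is
$$\frac{(m-1)(k+m)}{(k+1)(k+m-1)}\,h_k\le\frac{m-1}k\,h_k.$$

(c) Across any other facet $y_\sigma$ does not change, so $\beta_F=0$.

The facets in the hyperplanes $\sum v_i\in\Z$ fall into $(m-1)!$ classes under translation by $\Z^m$. So do those in the hyperplanes $v_i\in\Z$, for each $i$. The point $J$ is the $j$-th vertex of at most one facet in each class. Thus, in the notation of Lemma \ref{brackets},
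$$\alpha_{jJ}\le(m-1)!\Big(h_k-h_{k-1}+\frac{m-1}kh_k\Big),$$
and $\theta\alpha_{jJ}\le1-1/n$ by \eqref{condition}. Also $\sum\alpha_{jJ}=mn^{m-1}$, and $-\log(1-\alpha)\le2\alpha\log n$ for $0\le\alpha\le1-1/n$. Lemmas \ref{degenerate} and \ref{brackets} and \eqref{limit2} now give
$$\log\E\,e^{-\theta\Phi_G}\le-\theta\Big(T+\sum_k\mu_k\ell_k(\tau_k)\Big)+2\theta mn^{m-1}\log n.$$
The theorem follows from Lemma \ref{meanPhi}.\qed

\section{Zeros in a ball: Proof of Theorem \ref{ball}}\label{s-ball}

We use the radial ensemble with $n=N$ and $b_k=\binom Nk$. In this section the constants depend on $m$ and $r$. Put
$$\tau=\log r^2,\qquad \pi_k=\binom Nkx^k(1-x)^{N-k},\qquad d_k=\binom{k+m-1}{m-1}.$$
Then $d_k$ is the dimension of the space of forms of degree $k$, and
$$\tau_k-\tau=\log(\pi_k/\pi_{k+1})=O(\log N).$$
Let $q\le N$ be an integer with $q-xN\ge\frac12\sqrt{N\log N}$, and write $\mathcal E=(q-xN)N^{m-1}\log N$. We shall prove that
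\begin{equation}\label{discrete}
\log\Prob(\ncal^U_N\ge q^m)=-m\sum_{k=0}^Nd_k\log^+\frac{\pi_k}{\pi_q}+O(\mathcal E).
\end{equation}

We have $\log\pi_k=-ND(k/N)+O(\log N)$, and $D(v)$ is comparable to $(v-x)^2$ on $[0,1]$. Hence for each fixed $C$,
\begin{equation}\label{count}
\#\{k:\pi_k\ge N^{-C}\pi_q\}=O(q-xN).
\end{equation}
Comparing the sum in \eqref{discrete} with an integral therefore shows that its right side is $-N^{m+1}I(q/N)+O(\mathcal E)$. Changing $y$ by at most $1/N$ changes $N^{m+1}I(y)$ by $O((y-x)N^m\log N)$. So \eqref{discrete}, for $q=\lfloor yN\rfloor$ and $q=\lceil yN\rceil$, implies Theorem \ref{ball}.

\subsection{The upper bound}

For large $N$ we have $\tilde\tau:=\tau_{q-1}>\tau$. Let $G=\max(\tau,\cdot)$ and $\tilde G=\max(\tilde\tau,\cdot)$. If $\ncal^U_N\ge q^m$, then $\Phi_{\tilde G}-\Phi_G\ge q^m(\tilde\tau-\tau)$. On the other hand, Lemma \ref{meanPhi} gives
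$$\E(\Phi_{\tilde G}-\Phi_G)=q^m(\tilde\tau-\tau)-\sum_{k<q}\mu_k(\tau_k-\tau)^++O(N^{m-1}\log N).$$
Our event is scale invariant, so we may restrict to $|c|^2\le2d$. Applying Lemma \ref{sup} to $\Phi_{\tilde G}$, we see that the event then implies
\begin{equation}\label{small}
\Phi_G-\E\Phi_G\le-\sum_{k<q}\mu_k(\tau_k-\tau)^++CN^{m-1}\log N.
\end{equation}

Let $q'$ be the least $k$ with $\pi_k\ge\pi_q$, and let $S_k=\sum_{q'\le l<k}d_l$. Define $\theta$ and $h_k$ by
$$\theta\,(m-1)!\,h_k=\Big(1-\frac1N\Big)\frac{S_k}{d_k}\quad(k\le q),\qquad h_k=1\quad(k\ge q).$$
Then $0<\theta\le q-q'=O(q-xN)$ and $h_0=0$. For $k\ge q'$ we have
$$\frac{S_k}{d_k}=\frac km-\frac1{d_k}\binom{q'+m-1}m,$$
so the $h_k$ are nondecreasing. Condition \eqref{condition} holds for $k\le q$ because $d_k/d_{k-1}=(k+m-1)/k$. It holds for $k>q$ because $\theta(m-1)!\le(1-1/N)\,q/m$.

Apply Theorem \ref{moment} with $\ell_k(v)=\tau+h_k(v-\tau)$. By \eqref{small} and Markov's inequality,
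$$\log\Prob(\ncal^U_N\ge q^m)\le-\theta\sum_{k<q}\mu_kh_k(\tau_k-\tau)+O(\mathcal E).$$
Only the terms $q'<k<q$ are nonzero, and for these $\theta\mu_kh_k=mS_k+O(N^{m-1})$. Summation by parts gives
$$\sum_{k<q}S_k\log\frac{\pi_k}{\pi_{k+1}}=\sum_{q'\le l<q}d_l\log\frac{\pi_{l+1}}{\pi_q}=\sum_{l}d_l\log^+\frac{\pi_l}{\pi_q}+O(\mathcal E).$$
This proves the upper bound in \eqref{discrete}.

\subsection{The lower bound}

Let $p^{(k)}$ be the homogeneous part of degree $k$ of $(1+r^2)^{-N/2}p$, and let $c^{(k)}\in\C^{md_k}$ be the corresponding block of $c$. On $\partial U$ we have $|p^{(k)}|^2\le\pi_k|c^{(k)}|^2$.

The restriction of $\pi_q^{-1/2}|p^{(q)}|$ to $\partial U$ is a function on $\CP^{m-1}$. At each point it is the norm of a standard Gaussian vector in $\C^m$. With probability at least $\frac34$ its Lipschitz constant is at most $N^{C_1}$. A $\delta$-net of $\CP^{m-1}$ has $O(\delta^{2-2m})$ points, and at each of them the function is below $2N^{C_1}\delta$ with probability at most $(2N^{C_1}\delta)^{2m}$. Taking $\delta$ to be a large negative power of $N$, we find that
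$$\min_{\partial U}|p^{(q)}|^2\ge N^{-C_2}\pi_q$$
with probability at least $\frac12$.

Suppose in addition that $|c^{(k)}|^2\le\ep_k:=N^{-C_2-3}\pi_q/\pi_k$ for all $k\ne q$. By Rouch\'e's theorem for holomorphic maps, $p$ then has as many zeros in $U$ as $p^{(q)}$, namely $q^m$. The conditions on the different blocks are independent, and
$$\Prob\big(|c^{(k)}|^2\le\ep_k\big)\ge\max\left\{1-\frac{md_k}{\ep_k},\ \Big(\frac{\min(\ep_k,1)}{2md_k}\Big)^{md_k}\right\}.$$
We use the first bound when $\ep_k\ge N^{m+1}$. By \eqref{count} there are $O(q-xN)$ other values of $k$, and for these we use the second. The product gives the lower bound in \eqref{discrete}.\qed

\subsection{The constant $\kappa_m$}\label{s-constant}

As $y\downarrow x$,
$$I(y)\sim\frac{2m}{3\,(m-1)!}\;\frac{x^{m-2}}{1-x}\,(y-x)^3.$$
The Fubini--Study volume of the sphere is
$$\vol_{2m-1}(\partial U)=\frac{2\pi^m}{(m-1)!}\,x^{m-1}\sqrt{x(1-x)}.$$
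Define $y$ by $t=(yN)^m-(xN)^m$. Under \eqref{range} we have $y-x\sim t/(mx^{m-1}N^m)$, and the error in Theorem \ref{ball} is of smaller order than the main term. Substitution gives
$$N^{m+1}I(y)\sim\kappa_m\,\frac{t^3}{N^{2m-1}\vol_{2m-1}(\partial U)^2}.$$
Thus Theorem \ref{main} holds for the upper tail of a ball in $\CP^m$.

\section{Local estimates}\label{s-local}

\subsection{The flat ensemble}

Write a system of degree $n$ as $p_j=\sum c_{jJ}z^J/\sqrt{J!}$. We attach to it a single quantity that controls both the equidistribution and the stability of its zeros.

\begin{prop}\label{flat}
There are constants $c_0,C>0$ depending only on $m$, and for each $n\ge2$ a measurable function $\dcal(p)\in[0,\infty]$, such that $\dcal(\lambda p)\le\dcal(p)$ for $\lambda\ge1$ and, in the flat ensemble,
\begin{equation}\label{defect}
\log\E\,e^{c_0\dcal}\le Cn^m\log n.
\end{equation}
Moreover, given $0<\eta\le\frac14$ and $\kappa>0$, the following hold when $n$ is large and $\dcal(p)<\infty$.
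\begin{enumerate}
\item[i)] If $\phi$ is a real $\mathcal C^2$ function supported in $|z|\le(1-2\eta)\sqrt n$, then
$$\Big|\sum_{p(z)=0}\phi(z)-\frac{m!}{\pi^m}\int_{\C^m}\phi\,\Big|\le\|\nabla^2\phi\|_\infty\big(\dcal(p)+1\big).$$
\item[ii)] Let $f$ be a holomorphic map with $|f-p|\le e^{-\kappa n}e^{|z|^2/2}$ for $|z|\le(1-\eta)\sqrt n$. Then all but at most $5\dcal(p)/(\kappa n)$ of the zeros of $p$ in $|z|\le(1-2\eta)\sqrt n$ can be matched with distinct zeros of $f$ at distance at most $e^{-\kappa n/4}$.
\end{enumerate}
\end{prop}

\begin{proof}
Here $\tau_k=\log(k+1)$. Let $G(v)=e^v/n$ for $v\le\log n$, and continue $G$ with slope $1$. The function $\rho=G(\log|z|^2)$ equals $|z|^2/n$ for $|z|^2\le n$. Let $\jcal=\det(z_i\,\partial p_j/\partial z_i)$, and define
$$Y=\E\Phi_G+mn^{m-1}(\log|c|^2+1)-\Phi_G(p),\qquad
Y'=\sum_{p(z)=0}\log\frac{\big(n^2|c|^2K(z)\big)^m}{|\jcal(z)|^2}.$$
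Both are scale invariant. We have $Y\ge0$ by Lemma \ref{sup}, and each term of $Y'$ is nonnegative by Hadamard's inequality. Set
$$\dcal=nY+Y'+n^m\log^+(1/|c|),$$
with $\dcal=\infty$ if $R(p)=0$. By H\"older's inequality, it suffices to prove \eqref{defect} for each of the three summands. For the third it is immediate, since $d\ge n^m/(m-1)!$.

For $nY$, apply Theorem \ref{moment} with $h_k=k/n$ and $\theta=n/(2\,m!)$. Take $\ell_0=0$, and for $k\ge1$ let $\ell_k$ be the tangent to $G$ at $\log k$. Since $G(\tau_k)-\ell_k(\tau_k)\le1/n$, restricting to $|c|^2\le2d$ gives $\log\E e^{\theta Y}\le Cn^m\log n$.

For $Y'$, consider
$$\Psi=mn\log|R(p)|^2+\sum_{p(z)=0}\log|\jcal(z)|^2.$$
By \eqref{poisson}, $e^\Psi$ is the squared modulus of a homogeneous polynomial in $c$. We find the leading coefficient in $u$ of this polynomial along the degeneration of \S\ref{s-degen}, with $W=W^0$. At $z_\sigma(u)$, the leading coefficient of $\jcal$ is
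$$\jcal_\sigma=\det\Big(\sum_{J\in\sigma}c_{jJ}\,e^{-V(J)/2}\zeta_\sigma^J\,J_i\Big)_{j,i}.$$
Since $\zeta_\sigma$ is a zero of the truncated system, we may replace $J_i$ by $J_i-J^0_i$ for a fixed $J^0\in\sigma$. The determinant then factors, and \eqref{cramer} and unimodularity give $\jcal_\sigma=\pm g_\sigma^m\prod_{F\subset\sigma}[F]$. By \eqref{affine} at $v=0$,
$$\log|\jcal_\sigma|^2=-mV_\sigma(0)+\sum_{F\subset\sigma}\big(1-m\lambda_{\sigma F}(0)\big)\log|[F]|^2.$$
The numbers $\lambda_{\sigma F}(0)$ cancel in pairs for interior facets, vanish for facets in the coordinate hyperplanes, and equal $n$ for top facets. Together with \eqref{initial}, this shows that $\Psi$ degenerates to
$$\Psi_0+\sum_\sigma\sum_{F\subset\sigma}\log|[F]|^2,\qquad\text{where }\ \Psi_0=mnT-m\sum_\sigma V_\sigma(0).$$
Each vertex lies in a bounded number of facets. So Lemmas \ref{degenerate} and \ref{brackets} give $\E e^{-c_1(\Psi-\Psi_0)}\le2^d$ for some $c_1=c_1(m)>0$.

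By Stirling's formula,
$$-V_\sigma(0)=\sum_i\big(a_i\log(a_i+1)-\log a_i!\big)=k(\sigma)+O(\log n),$$
while $\psi(\tau_k)\le k+1$. Lemmas \ref{sup} and \ref{meanPhi} thus give $mn\,\Phi_{\psi/n}\le\Psi_0+Cn^m\log n$ for $|c|^2\le2d$. Since
$$Y'=mn\,\Phi_{\psi/n}-\Psi+mn^m\log(n^2|c|^2),$$
this completes the proof of \eqref{defect}.

To prove (i), normalize $\|\nabla^2\phi\|_\infty=1/n$, so that $\rho\pm\phi$ are psh. Lemma \ref{sup} applied to $\Phi_{\rho\pm\phi}$ shows that $\sum\phi(z)$ differs from its expectation by at most $Y$. On the support of $\phi$, the function $\log K-|z|^2$ and its first two derivatives are exponentially small in $n$. So the expectation differs from $\frac{m!}{\pi^m}\int\phi$ by less than $1/n$.

Part (ii) is vacuous if $|c|\le e^{-\kappa n/2}$, since then $5\dcal/(\kappa n)\ge n^m$. Otherwise, discard the zeros whose term in $Y'$ exceeds $\kappa n/5$. Let $z$ be a remaining zero in $|z|\le(1-2\eta)\sqrt n$, and put $A=|c|e^{|z|^2/2}$. By Cauchy's estimates, the first and second derivatives of $p$ are $O(nA)$ within distance $n^{-1/2}$ of $z$. Since $K(z)\ge\frac12e^{|z|^2}$ and $|z_i|\le\sqrt n$, we have $|\det\nabla p(z)|\ge e^{-\kappa n/10}A^m$. Hence the least singular value of $\nabla p(z)$ is at least $e^{-\kappa n/9}A$.

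It follows that $z$ is the only zero of $p$ within distance $2e^{-\kappa n/4}$, and that $|p|\ge\frac12e^{-13\kappa n/36}A$ on the sphere of radius $e^{-\kappa n/4}$ about $z$. On this sphere $|f-p|\le2e^{-\kappa n/2}A$. Rouch\'e's theorem gives a zero of $f$ inside it, and the balls belonging to different zeros are disjoint.
\end{proof}

\subsection{Taylor polynomials of random sections}

We return to $M$. \emph{From now on, distances, derivatives and volumes are taken in the metric $N\omega$}, except that $\vol_{2m-1}(\partial U)$ keeps its original meaning.

At each point of $M$ there are holomorphic coordinates $\xi$ and a frame $e_L$ such that $-\log\|e_L\|_h^2=|\xi|^2+O(|\xi|^4)$, with bounds uniform in the point. These coordinates can be rotated by any unitary matrix. By a \emph{chart} we mean the rescaled coordinates $z=\sqrt N\xi$, in which we write a section as $(N/\pi)^{m/2}f(z)e_L^N$. The contribution of a ball $|z|^2=O(n)$ to its squared $L^2$ norm is
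\begin{equation}\label{norm}
e^{O(1+n^2/N)}\int_{\text{ball}}|f|^2e^{-|z|^2}\frac{dz}{\pi^m}.
\end{equation}
Let $\Omega$ be the event $\sum_j\|s_j\|^2\le N^{m+2}$. Its complement has probability at most $e^{-N^{m+2}/4}$ for large $N$.

\begin{lem}\label{jets}
Given $0<\eta\le\frac14$ and $A\ge1$, there are $C,\kappa>0$ with the following property. Let $N\ge2$ and $C\log N\le n\le N/C$. Consider charts and integers $n_i\in[n,An]$ such that the balls $|z|<(1+\eta)\sqrt{n_i}$ are disjoint. Let $f^i$ represent $s$ in the $i$-th chart, and let $p^i$ be its Taylor polynomial of degree $n_i$. Put $\delta=C(1+n^2/N)$. Then:
\begin{enumerate}
\item[i)] the joint covariance matrix of the coefficients of all the $p^i$, in the bases $z^J/\sqrt{J!}$, has its eigenvalues in $[e^{-\delta},e^\delta]$;
\item[ii)] on $\Omega$, we have $|f^i-p^i|\le e^{-\kappa n_i}e^{|z|^2/2}$ for $|z|\le(1-\eta)\sqrt{n_i}$;
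\item[iii)] $\log\E\exp\big(c_0\sum_i\dcal(p^i)\big)\le C(\log N+n^2/N)\sum_in_i^m$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $z^J/\sqrt{J!}$ are orthogonal for the integral in \eqref{norm}. Their squared norms on $|z|<r$ are $\Prob(\Gamma_{|J|+m}<r^2)$, where $\Gamma_k$ is a gamma variable of shape $k$. If $|J|\le n_i$ and $r\ge(1+\eta/2)\sqrt{n_i}$, this is $1-O(e^{-c'n})$ with $c'=c'(\eta)>0$. So the map from a section to its Taylor coefficients has norm at most $e^{O(1+n^2/N)}$. This gives the upper bound in (i).

For the lower bound we use peak sections, as in \cite{Ti}. Given a coefficient vector $a$, cut off the corresponding polynomials between the radii $(1+\eta/2)\sqrt{n_i}$ and $(1+\eta)\sqrt{n_i}$, and add them. This gives a smooth section $g$ with
$$\|g\|^2\le e^{O(1+n^2/N)}|a|^2,\qquad\|\bar\partial g\|^2\le e^{O(1+n^2/N)-c'n}|a|^2.$$
For large $N$, H\"ormander's estimate \cite[Ch.~VIII]{De} provides $g'$ with $\bar\partial g'=\bar\partial g$ and $\|g'\|=O(\|\bar\partial g\|)$. The section $g'$ is holomorphic on the inner balls. By the preceding paragraph, its Taylor coefficients have norm at most $|a|/2$ if $C$ is large. Thus $a\mapsto g-g'$ is an approximate right inverse of the Taylor map. A Neumann series gives a right inverse of norm $e^{O(1+n^2/N)}$, which proves (i).

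For (ii), note that $\Prob(\Gamma_{k+m}<n_i)\ge e^{-n_i}n_i^{k+m}/(k+m)!$. The Cauchy--Schwarz inequality on the ball of radius $\sqrt{n_i}$ then gives, on $\Omega$,
$$|f^i-p^i|^2\le e^{O(1+n^2/N)}N^{m+2}\,e^{n_i}\sum_{k>n_i}\Big(\frac{k+m}{n_i}\Big)^m\Big(\frac{|z|^2}{n_i}\Big)^k.$$
For $v=|z|^2/n_i\le(1-\eta)^2$ the sum is $O(v^{n_i})$, and $1+\log v-v$ is bounded above by a negative constant. This proves (ii) for large $C$.

By (i), the density of the coefficients is at most $\exp\big(O(1+n^2/N)\sum n_i^m\big)$ times the density of a standard Gaussian vector dilated by a factor $\lambda\ge1$. So (iii) follows from \eqref{defect} and the monotonicity of $\dcal$.
\end{proof}

For a function $\chi$ on $M$, write $Z(\chi)=\sum_{s(z)=0}\chi(z)$. Proposition \ref{flat}(ii) produces zeros of $s$ but does not exclude additional ones. We therefore prove only lower bounds for $Z(\chi)$. This will suffice, because the total number of zeros is fixed.

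\begin{prop}\label{onescale}
There are $c',C>0$ depending only on $(M,L,h)$ such that the following holds. Let $N\ge2$ and $C\log N\le\ell^2\le N/C$. Let $\chi\ge0$ satisfy $|\nabla^k\chi|\le\ell^{-k}$ for $k=0,1,2$, and let $\mathcal V$ be the volume of the $\ell$-neighborhood of its support. Then for $v>0$,
$$\Prob\big(\Omega\cap\{Z(\chi)-\E Z(\chi)\le-v\}\big)\le\exp\big(-c'\ell^2v+C\mathcal V(\log N+\ell^4/N)\big).$$
\end{prop}

\begin{proof}
Take $n=\lceil\ell^2\rceil$ and $\eta=\frac14$. Using a partition of unity associated with a maximal $\ell/10$-separated set, write $\chi$ as a sum of $O(\mathcal V/n^m)$ functions $\chi_i\ge0$. Each is supported in the ball $|z|\le\frac12\sqrt n$ of a chart and satisfies $|\nabla^k\chi_i|=O(\ell^{-k})$. The charts split into a bounded number of families, to each of which Lemma \ref{jets} applies.

On $\Omega$, Proposition \ref{flat} gives
$$Z(\chi_i)\ge\frac{m!}{\pi^m}\int_{\C^m}\chi_i-C\big(\dcal(p^i)/n+1\big).$$
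By \eqref{mean}, the first term on the right is $\E Z(\chi_i)+O(n^{m+1}/N)$. Summing, we get
$$n\big(\E Z(\chi)-Z(\chi)\big)\le C\sum_i\dcal(p^i)+C\mathcal V(1+n^2/N).$$
Now apply Lemma \ref{jets}(iii), H\"older's inequality over the families, and Markov's inequality.
\end{proof}

\section{Zeros in a domain: Proof of Theorem \ref{main}}\label{s-domain}

The following comparison shows that the tails in the range \eqref{range} depend only on the volume of the rescaled boundary.

\begin{prop}\label{transfer}
Let $(M,L,h,U)$ and $(M',L',h',U')$ be as in Theorem \ref{main}, both of dimension $m$. Consider a sequence of triples $(N,N',t)$ such that $N\to\infty$, \eqref{range} holds, and
$$\Sigma:=N^{m-1/2}\vol_{2m-1}(\partial U)\sim(N')^{m-1/2}\vol_{2m-1}(\partial U').$$
Let $X=\ncal^U_N-\E\ncal^U_N$, define $X'$ in the same way, and put $Q=t^3/\Sigma^2$. Then for all $\ep,A>0$,
$$\Prob(X\le-t)\le e^{o(Q)}\Big[\Prob\big(X'\ge(1-3\ep)t\big)+e^{-AQ}\Big].$$
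\end{prop}

\begin{proof}
Let $w=t/\Sigma$, which is the width of a layer of volume $t$ along $\partial U$. By \eqref{range},
\begin{equation}\label{w}
Q=w^2t,\qquad\log N=o(w^2),\qquad w^2=o(N).
\end{equation}
Call an event \emph{negligible} if its probability is $O(e^{-AQ})$. The complement of $\Omega$ is negligible. We use three constants, chosen in this order: $B$ large, then $\eta$ small, then $\Lambda$ large.

\medskip\noindent{\it Step 1: packing the boundaries.}
Fix finitely many disjoint closed balls in the open unit cube of $\R^{2m-1}$ that cover all but $\eta$ of its volume. Since $w=o(\sqrt N)$, all but a fraction $o(1)$ of $\partial U$ can be divided into pieces that are $(1+o(1))$-bi-Lipschitz images of a cube of side $\Lambda w$. The same is true of $\partial U'$, and we may keep the same number of pieces on both boundaries.

Placing the dilated packing in each piece gives centers on $\partial U$ and on $\partial U'$, with a common list of radii $r_i\in[c_\eta\Lambda w,\Lambda w/2]$. Put $n_i=\lfloor(1-2\eta)^2r_i^2\rfloor$.

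In a chart of radius $O(w)$, the boundary lies within $O(w^2/\sqrt N)=o(w)$ of a hyperplane. Move each center into $U$ by a suitable distance $o(w)$, and rotate its chart. We can then arrange that the balls $|z|<(1+\eta)\sqrt{n_i}$ are disjoint, and that in each of them
\begin{equation}\label{half}
\{\Re z_1<1\}\subset U\subset\{\Re z_1<o(w)\}.
\end{equation}
On $M'$ we do the same, but with $-z_1$ in place of $z_1$ in \eqref{half}.

Let $\phi_i(z)=\phi_0(|z|/\sqrt{n_i})$, where $\phi_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,1-3\eta]$ and to $0$ beyond $1-2\eta$. Put $\phi=\sum_i\phi_i$, and define
$$S_-=\sum_i\sum_{\substack{p^i(z)=0\\ \Re z_1<0}}\phi_i(z),\qquad
S_+=\sum_i\sum_{\substack{p^i(z)=0\\ \Re z_1\ge0}}\phi_i(z),\qquad
\bar S=\frac{m!}{2\pi^m}\sum_i\int_{\C^m}\phi_i.$$
Define $S'_\pm$ by the same formulas from the Taylor polynomials on $M'$.

\medskip\noindent{\it Step 2: zeros in the balls.}
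We have $\sum n_i^m=O(t)$. By \eqref{w}, the right side of Lemma \ref{jets}(iii) is $o(Q)$. So outside a negligible event, $\sum\dcal(p^i)\le(A+1)Q/c_0$, and then
$$\sum_i\big(\dcal(p^i)/n_i+1\big)\le C_\eta(A+1)\,t/\Lambda^2+o(t).$$
If $\Lambda$ is large, Proposition \ref{flat}, Lemma \ref{jets}(ii) and \eqref{half} give
\begin{equation}\label{inballs}
S_-+S_+\ge2\bar S-\ep t,\qquad Z(\mathbf 1_U\phi)\ge S_--\ep t/4
\end{equation}
outside a negligible event. Also, by \eqref{mean} and \eqref{half},
\begin{equation}\label{meanballs}
\E Z(\mathbf 1_U\phi)=\bar S+o(t).
\end{equation}

\medskip\noindent{\it Step 3: the remaining zeros.}
We claim that outside a negligible event,
\begin{equation}\label{rest}
Z\big(\mathbf 1_U(1-\phi)\big)\ge\E Z\big(\mathbf 1_U(1-\phi)\big)-\ep t/2.
\end{equation}
Let $\varrho$ be the distance to $\partial U$. Choose a $\mathcal C^2$ function $\chi_0$ with $0\le\chi_0\le\mathbf 1_U$, equal to $1$ on $U\cap\{\varrho\ge Bw\}$, and with $|\nabla^k\chi_0|\le C(Bw)^{-k}$ for $k\le2$. Put $\chi=(1-\phi)\chi_0$.

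If $\Lambda$ is large, $\chi$ satisfies derivative bounds of the same form, with a constant independent of $B,\eta,\Lambda$. Moreover, $\phi=1$ on all but a fraction $O(\eta)$ of the layer $\{\varrho\le Bw\}$. Thus $\chi\le\mathbf 1_U(1-\phi)$, and for $\eta$ small,
$$\E Z\big(\mathbf 1_U(1-\phi)\big)-\E Z(\chi)\le C\eta Bt\le\ep t/8.$$

Let $j_0\ge1$ be the least integer with $4^{j_0}w^2\ge\sqrt{N\log N}$. Take a dyadic partition of unity $g_0,\dots,g_{j_0}$ in the variable $\varrho$, such that $g_j$ vanishes on $\{\varrho<2^j\Lambda w\}$ if $j>0$, and on $\{\varrho>2^{j+2}\Lambda w\}$ if $j<j_0$. The function $\chi$ is locally constant on $\{\varrho\ge2\Lambda w\}$. So, after division by a constant independent of $B,\eta,\Lambda$, the function $\chi g_j$ satisfies the hypotheses of Proposition \ref{onescale} with $\ell_j=2^jBw$. Below, $c''>0$ is also independent of $B,\eta,\Lambda$.

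For $j<j_0$, take $v=2^{-j}\ep t/8$. Here $\mathcal V=O(2^jt)$ and $\ell_j^4/N=O(\log N+w^4/N)=o(w^2)$. The exponent in Proposition \ref{onescale} is therefore at most
$$-2^j\big(c''\ep B^2-o(1)\big)Q,$$
uniformly in $j$.

For $j=j_0$, take $v=\ep t/8$. Now $\mathcal V=O(N^m)=O(t\sqrt N/w)$, and $\ell_j^2$ is comparable to $\max(w^2,\sqrt{N\log N})$. Hence
$$\frac{\mathcal V(\log N+\ell_j^4/N)}{\ell_j^2\,t}=O\Big(\frac{\sqrt{\log N}}w+\frac w{\sqrt N}\Big)=o(1),$$
and the exponent is at most $-c''\ep B^2Q$.

If $B$ is large in terms of $\ep$ and $A$, the union of these exceptional events is negligible. The values of $v$ add up to at most $3\ep t/8$, which proves \eqref{rest}.

\medskip\noindent{\it Step 4: the transfer.}
By \eqref{inballs}--\eqref{rest}, and the same argument on $M'$, we have outside negligible events
$$X\ge S_--\bar S-\ep t\ge\bar S-S_+-2\ep t,\qquad X'\ge S'_+-\bar S-\ep t.$$
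Therefore
\begin{align*}
\Prob(X\le-t)&\le\Prob\big(S_+\ge\bar S+(1-2\ep)t\big)+O(e^{-AQ}),\\
\Prob\big(S'_+\ge\bar S+(1-2\ep)t\big)&\le\Prob\big(X'\ge(1-3\ep)t\big)+O(e^{-AQ}).
\end{align*}
The events involving $S_+$ and $S'_+$ correspond to one and the same cone in the space of Taylor coefficients, which has dimension $O(t)$. By Lemma \ref{jets}(i), both Gaussian laws on this space have covariance between $e^{-\delta}$ and $e^\delta$, where $\delta=O(1+w^4/N)=o(w^2)$. Each density is thus at most $e^{O(\delta t)}$ times the density of a dilate of the other law. Dilation preserves cones, so the two probabilities differ by a factor $e^{o(Q)}$. The proposition follows.
\end{proof}

\medskip\noindent{\it Proof of Theorem \ref{main}:\/}
Almost surely no zero lies on $\partial U$, and the total number of zeros is fixed. So replacing $U$ by $M\smallsetminus\overline U$ changes the sign of $X=\ncal^U_N-\E\ncal^U_N$. It therefore suffices to prove, for every $U$, the upper bound for $\Prob(X\le-t)$ and the lower bound for $\Prob(X\ge t)$.

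Fix a ball $U_0\subset\C^m\subset\CP^m$, and choose degrees on $\CP^m$ for which the rescaled volume of $\partial U_0$ is asymptotic to $\Sigma$. Take $A>\kappa_m$ and $\ep$ small. Proposition \ref{transfer} with $U'=U_0$, together with \S\ref{s-constant}, gives
$$\limsup Q^{-1}\log\Prob(X\le-t)\le-(1-3\ep)^3\kappa_m.$$
Next apply Proposition \ref{transfer} with $\CP^m\smallsetminus\overline{U_0}$ as the first domain, $U$ as the second, and $t/(1-3\ep)$ in place of $t$. Again by \S\ref{s-constant},
$$\liminf Q^{-1}\log\Prob(X\ge t)\ge-(1-3\ep)^{-3}\kappa_m.$$
Letting $\ep\to0$ completes the proof.\qed

\end{document}
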